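\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Tor}{\operatorname{Tor}\nolimits}
\newcommand{\Ker}{\operatorname{Ker}\nolimits}
\newcommand{\Coker}{\operatorname{Coker}\nolimits}
\renewcommand{\Im}{\operatorname{Im}\nolimits}
\newcommand{\Spec}{\operatorname{Spec}\nolimits}
\newcommand{\Proj}{\operatorname{Proj}\nolimits}
\newcommand{\repdim}{\operatorname{repdim}\nolimits}
\newcommand{\stmod}{\operatorname{stmod}\nolimits}
\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\Dsg}{\mathsf{D}_{\mathrm{sg}}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}

\newtheorem{theorem}{Theorem}[section]
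\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Singularity categories of complete intersections]{On the Dimension of Singularity Categories of Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a complete intersection of embedding dimension $n$ and codimension $c$, essentially of finite type over its algebraically closed residue field. We show that the dimension of the singularity category of $A$ is at most $2(n+c-2)$, whatever the relations are, and that it is at least $n+c-2$ when the relations have order at least $2n$. It follows that the group algebra of an elementary abelian $p$-group of rank $r$ has representation dimension exactly $2r$ when $p \geq 2r$.
\end{abstract}

\maketitle

\section{Introduction}

The support varieties of L.\ Avramov and R.-O.\ Buchweitz \cite{Avr, AvB} spread the modules over a complete intersection of codimension $c$ out over a projective space of dimension $c-1$. By theorems of P.A.\ Bergh \cite{Be1} and of L.\ Avramov and S.\ Iyengar \cite{AvI}, every closed subset of this space belongs to some module. The construction behind these theorems also shows that the singularity category has dimension at least $c-1$ in the sense of R.\ Rouquier, see \cite{Be2, BIKO}. This bound is attained by elementary abelian $2$-groups \cite{Ro1}, and one may ask whether the varieties account for the size of the category in general. The general upper bounds we know of, such as those in \cite{BFK, DaT, Ro2}, say little about this question. They involve the Loewy length of the ring or of a Jacobian quotient, and so they grow with the orders of the relations.

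The two main results below determine the dimension up to a factor of two, as soon as the relations have high order. Let $n$ be the embedding dimension. The first result says that the dimension is at least $n+c-2$ if the relations have order at least $2n$. In the Artinian case this is twice the bound given by the varieties. It yields the exact representation dimension of truncated polynomial algebras with large exponents, and in particular the formula
$$\repdim k(\mathbb{Z}/p)^r = 2r \qquad \text{for } p = \operatorname{char} k \geq 2r.$$
This number was known to lie between $r+1$ and $2r$, see \cite{Op1, BeO}. The second result says that the dimension of the singularity category is at most $2(n+c-2)$, with no condition on the relations or on the singular locus. A similar bound holds for the derived category.

We fix an algebraically closed field $k$ of any characteristic, the local ring $(Q, \n)$ of a closed point on a smooth $k$-variety of dimension $n$, and a regular sequence $f_1, \dots, f_c$ in $\n^2$ with $c \geq 1$. We put
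$$A = Q/(f_1, \dots, f_c).$$
Every singular complete intersection which is the local ring of a closed point on a $k$-scheme of finite type has this form. This includes the finite dimensional ones.

Let us recall the invariants involved, referring to \cite{Ro1, Ro2} for more. For an object $G$ in a triangulated category $\mathsf{T}$, let $\langle G \rangle_1$ consist of the direct summands of finite sums of shifts of $G$. Let $\langle G \rangle_{i+1}$ consist of the direct summands of extensions of an object in $\langle G \rangle_i$ and an object in $\langle G \rangle_1$. The \emph{dimension} of $\mathsf{T}$ is
$$\dim \mathsf{T} = \inf \{ d \geq 0 \mid \mathsf{T} = \langle G \rangle_{d+1} \text{ for some } G \in \mathsf{T} \}.$$
We use two standard facts. Call an exact functor $\mathsf{T} \to \mathsf{T}'$ \emph{dense} if every object of $\mathsf{T}'$ is a summand of an object in its image. If there is such a functor, then $\dim \mathsf{T}' \leq \dim \mathsf{T}$. Call a morphism a \emph{$G$-ghost} if it is sent to zero by $\Hom(G[j],-)$ for every integer $j$. The ghost lemma \cite[Lemma 4.11]{Ro2} says that if a composite of $e$ such morphisms is nonzero, then its source does not lie in $\langle G \rangle_e$.

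For a Noetherian ring or scheme, $\Db(-)$ denotes the bounded derived category of finitely generated modules or coherent sheaves. The \emph{singularity category} $\Dsg(-)$ is its quotient by the perfect complexes. For a selfinjective algebra $\Lambda$ this is the stable module category $\stmod \Lambda$. The \emph{representation dimension} $\repdim \Lambda$, introduced in \cite{Aus}, is the least global dimension of the endomorphism ring of a generator-cogenerator.

Finally, we shall pass from $A$ to a hypersurface. Put $U = \Proj Q[\chi_1, \dots, \chi_c]$, and let $Z \subseteq U$ be the divisor defined by $\chi_1 f_1 + \cdots + \chi_c f_c$. Its fibre over the closed point of $\Spec Q$ is the projective space in which the support varieties live. Let $i \colon \mathbb{P}^{c-1}_A \to Z$ be the inclusion, which is a regular embedding, and let $q \colon \mathbb{P}^{c-1}_A \to \Spec A$ be the projection. D.\ Orlov proved in \cite[Section 2]{Or2} that $i_*q^* \colon \Db(A) \to \Db(Z)$ is fully faithful and induces an equivalence
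\begin{equation}\label{orlov}
\Dsg(A) \simeq \Dsg(Z);
\end{equation}
see also \cite{BuW}. In particular, the right adjoint $Rq_* i^! \colon \Db(Z) \to \Db(A)$ is dense.

\section{Realizing families of modules}

We begin with some notation. Choose an index $o \in \{ 1, \dots, c \}$, write $s_j = \chi_j / \chi_o$, so that $s_o = 1$, and put
$$S = Q[s_j \mid j \neq o], \qquad W = s_1f_1 + \cdots + s_cf_c.$$
Then $\Spec S/(W)$ is open in $Z$. Restriction to an open subscheme is dense, so (\ref{orlov}) gives
$$\dim \Dsg(A) \geq \dim \Dsg(S/(W)).$$
The category on the right is equivalent to the homotopy category of matrix factorizations of $W$, see \cite[Section 3]{Or1}. Its objects are pairs $(P,d)$, where $P$ is a finitely generated $\mathbb{Z}/2$-graded projective $S$-module and $d$ is an odd endomorphism with $d^2 = W$. The morphisms from $(P',d')$ to the shifts of $(P,d)$ form the homology of $\Hom_S(P',P)$ for the differential
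$$\delta(\varphi) = d \varphi - (-1)^{|\varphi|} \varphi d'.$$

The next lemma obtains ghosts by differentiating a family of factorizations. If $B = k[z_1, \dots, z_e]$ and $\beta \in k^e$, then we write $u(\beta)$ for the specialization at $\beta$ of an element or a matrix $u$ over $S \otimes_k B$.

\begin{lemma}\label{jacobian}
Suppose that $W = u_1w_1 + \cdots + u_mw_m$ in $S \otimes_k B$, where $m \geq e$, and put
$$J = \det \left( \partial u_l / \partial z_i \right)_{1 \leq i,l \leq e}.$$
Suppose also that, for every $\beta \in k^e$, the element $J(\beta)$ lies outside the ideal of $S$ generated by all the $u_l(\beta)$ and $w_l(\beta)$. Then $\dim \Dsg(A) \geq e$.
\end{lemma}

\begin{proof}
We may assume $e \geq 1$. Let $P$ be the exterior algebra over $S$ on generators $\xi_1, \dots, \xi_m$. Denote multiplication by $\xi_l$ by $\mu_l$, and contraction with the dual basis vector by $\iota_l$. The endomorphism
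$$d = \sum_{l=1}^m (u_l \iota_l + w_l \mu_l)$$
of $P \otimes_k B$ has square $W$, so each $\beta$ gives a factorization $P_\beta = (P, d(\beta))$. Write $\partial_i = \partial / \partial z_i$. As $\partial_i W = 0$, the map $\partial_i d$ anticommutes with $d$. Hence $\kappa_i = (\partial_i d)(\beta)$ is a morphism $P_\beta \to P_\beta[1]$.

Apply $\kappa_1 \cdots \kappa_e$ to $\xi_1 \wedge \cdots \wedge \xi_e$, and take the component of exterior degree zero. Only the contractions contribute, and the result is $\pm J(\beta)$. On the other hand, the matrix entries of a nullhomotopic endomorphism of $P_\beta$ lie in the ideal generated by the entries of $d(\beta)$. By assumption, then, the composite
$$\kappa_1 \cdots \kappa_e \colon P_\beta \to P_\beta[e]$$
is nonzero in the homotopy category, for every $\beta$.

Now let $G = (P',d')$ be any factorization. By the ghost lemma, it suffices to find a point $\beta$ at which all the $\kappa_i$ are $G$-ghosts. Consider the finitely generated $S \otimes_k B$-module $C = \Hom_S(P',P) \otimes_k B$, with the differential $\delta$ defined by $d$ and $d'$. Since $S$ is a localization of a finitely generated $k$-algebra, generic flatness gives a nonzero $h \in B$ such that $(\Coker \delta)_h$ is flat over $B_h$. Choose $\beta$ with $h(\beta) \neq 0$. The inclusion $\Im \delta \subseteq C$ remains injective after specializing at $\beta$, and therefore the map $\Ker \delta \to \Ker \delta(\beta)$ is surjective.

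Thus every morphism from a shift of $G$ to $P_\beta$ is represented by $\varphi(\beta)$, for a homogeneous $\varphi \in C$ with $\delta(\varphi) = 0$. Differentiating this equation, and using $\partial_i d' = 0$, we obtain
$$(\partial_i d) \varphi + \delta (\partial_i \varphi) = 0.$$
So $\kappa_i \varphi(\beta)$ is nullhomotopic, and $\kappa_i$ is a $G$-ghost.
\end{proof}

We can now prove the first main result. The family we use has two kinds of parameters. There are $c-1$ of them which cut the support variety down to a moving point, as in \cite{Be1, AvI}. The other $n-1$ move the module while its variety stays fixed.

\begin{theorem}\label{lower}
If $f_1, \dots, f_c$ belong to $\n^{2n}$, then $\dim \Dsg(A) \geq n+c-2$.
\end{theorem}

\begin{proof}
Let $x_1, \dots, x_n$ be a regular system of parameters for $Q$. Take $o=1$ and $e = n+c-2$, and let $B = k[y_2, \dots, y_n, b_2, \dots, b_c]$. Let $u_1, \dots, u_{e+1}$ be the elements
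$$x_2 - y_2x_1, \ \dots, \ x_n - y_nx_1, \quad s_2 - b_2, \ \dots, \ s_c - b_c, \quad x_1^n,$$
and let $I$ be the ideal they generate in $S \otimes_k B$. Then $\n^n \subseteq I$, so $W$ belongs to $I^2$. We may therefore write $W = \sum u_lw_l$ with every $w_l$ in $I$.

For each $\beta$, the quotient of $S$ by the elements $u_l(\beta)$ and $w_l(\beta)$ is $k[x_1]/(x_1^n)$. The Jacobian matrix of $u_1, \dots, u_e$ is diagonal, with determinant $\pm x_1^{n-1}$. This is nonzero in the quotient, and Lemma \ref{jacobian} applies.
\end{proof}

For truncated polynomial algebras this bound is the exact value.

\begin{corollary}\label{truncated}
Let $A = k[x_1, \dots, x_c]/(x_1^{a_1}, \dots, x_c^{a_c})$, where $a_i \geq 2c$ for all $i$. Then
$$\dim \stmod A = 2c-2 \qquad \text{and} \qquad \repdim A = 2c.$$
In particular, if $k$ has characteristic $p \geq 2r$, then $\repdim k(\mathbb{Z}/p)^r = 2r$.
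\end{corollary}

\begin{proof}
Here $n=c$, so the theorem gives $\dim \stmod A \geq 2c-2$. By \cite[Section 3]{Ro1}, a selfinjective algebra $\Lambda$ which is not semisimple satisfies $\dim \stmod \Lambda + 2 \leq \repdim \Lambda$. The algebra $k[x]/(x^a)$ has finite representation type, so its representation dimension is at most $2$ by \cite{Aus}. Over a perfect field, representation dimension is subadditive under tensor products \cite{Xi}. Altogether
$$2c \leq \dim \stmod A + 2 \leq \repdim A \leq 2c. \qedhere$$
\end{proof}

For example, the group algebras of $\mathbb{Z}/5 \times \mathbb{Z}/5$ in characteristic $5$ and of $\mathbb{Z}/4 \times \mathbb{Z}/4$ in characteristic $2$ have representation dimension $4$. When $p$ is small compared to the rank, we can still apply the lemma after dividing the variables into blocks. For elementary abelian groups, the resulting bound is exact both for $p=2$, where it is the value found in \cite{Ro1}, and for $p \geq 2r$.

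\begin{theorem}\label{groups}
Let $k$ have characteristic $p$, and let $\Gamma$ be a finite group of $p$-rank $r \geq 1$. Then
$$\repdim k\Gamma - 2 \geq \dim \stmod k\Gamma \geq 2r - 1 - \lceil 2r/p \rceil.$$
If $p \geq 2r$ and the Sylow $p$-subgroups are elementary abelian, then $\dim \stmod k\Gamma = 2r-2$.
\end{theorem}

\begin{proof}
The first inequality is again from \cite{Ro1}. Let $E \subseteq \Gamma$ be elementary abelian of rank $r$. Restriction $\stmod k\Gamma \to \stmod kE$ is dense by the Mackey formula. If $E$ is a Sylow subgroup, then induction is dense as well, so the last statement follows from Corollary \ref{truncated}. It remains to prove the second inequality for $A = kE$. Here $Q$ is the local ring of $k[x_1, \dots, x_r]$ at the origin, and $W = \sum s_ix_i^p$.

Write $r = ap+a'$ with $0 \leq a' < p$. Divide $\{ 1, \dots, r \}$ into $a$ blocks of size $p$ and, if $a' > 0$, one block of size $a'$. Call a block \emph{short} if its size is at most $p/2$, and \emph{long} otherwise. If there are $\sigma$ short and $\lambda$ long blocks, then
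$$2 \lambda + \sigma = \lceil 2r/p \rceil.$$
Choose a \emph{leader} in each block. Write $j(i)$ for the leader of the block containing $i$, and $m_j$ for the size of the block led by $j$. A long block has at least two elements, so we can choose the index $o$ so that it does not lead a long block.

Let $B$ have a variable $y_i$ for each index $i$ which is not a leader, and a variable $b_i$ for each index $i \neq o$ which does not lead a long block. The number of variables is
$$e = (r - \lambda - \sigma) + (r - 1 - \lambda) = 2r - 1 - \lceil 2r/p \rceil.$$
As $u_1, \dots, u_e$ we take the corresponding elements $x_i - y_ix_{j(i)}$ and $s_i - b_i$. Their Jacobian determinant is $J = \pm \prod_j x_j^{m_j-1}$, the product being over the leaders. We add one more element to the list for each leader $j$. It is $x_j^{m_j}$ if the block is short, and
$$v_j = s_j + \sum_{i \neq j, \ j(i) = j} s_iy_i^p$$
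if the block is long. Let $I$ be the ideal generated by the whole list.

The terms of $W$ coming from a short block lie in $I^2$, as in the proof of Theorem \ref{lower}, because $2m_j \leq p$. The terms coming from a long block add up to
$$v_j \cdot x_j^p + \sum_{i \neq j, \ j(i) = j} (x_i - y_ix_j) \cdot s_i (x_i - y_ix_j)^{p-1}.$$
Hence $W = \sum u_lw_l$, where all the $u_l$ and $w_l$ lie in the ideal generated by $I$ and the powers $x_j^p$, with $j$ the leader of a long block. After specializing at any $\beta$, the quotient of $S$ by this ideal is the truncated polynomial algebra on the leaders $x_j$, with relations $x_j^{m_j}$ for the short blocks and $x_j^p$ for the long ones. Since $m_j \leq p$, the monomial $J$ is nonzero there, and Lemma \ref{jacobian} applies.
\end{proof}

\begin{remarks}
(i) The idea of testing a generator against a general member of a family is due to R.\ Rouquier \cite{Ro1, Ro2} and S.\ Oppermann \cite{Op1, Op2}. Lemma \ref{jacobian} is a version of it for matrix factorizations. The modules $Q/(x_2 - y_2x_1, \dots, x_n - y_nx_1, x_1^n)$ correspond to points of projective space, and families of this kind are used in \cite{Op2}. What we add is that their ghosts survive in the singularity category, and have a nonzero product with the ghosts coming from the variety.

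(ii) Theorem \ref{lower} needs some condition on the orders of the relations. For $A = k(\mathbb{Z}/2)^c$ in characteristic $2$ the dimension is $c-1$.
\end{remarks}

\section{Generation}

For the upper bound we shall replace $Z$ by a divisor whose components are smooth, though it is usually not reduced. Filtering a sheaf by these components would cost one step for each of them, counted with multiplicity, and this number is not bounded in terms of $n$. We put all the steps of the filtration into one generator instead. The following lemma shows that the global dimension of its endomorphism ring is bounded independently of their number. The construction goes back to M.\ Auslander \cite{Aus}; related endomorphism rings are studied in \cite{BIKR, DFI}, and sheaves of such algebras in \cite{KuL}. We abbreviate ``maximal Cohen-Macaulay'' to MCM.

\begin{lemma}\label{local}
Let $(T, \mathfrak{t})$ be a regular local ring of dimension $d+1$, and let $h_1, \dots, h_N$ be elements of $\mathfrak{t} \setminus \mathfrak{t}^2$, with repetitions allowed. Put
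$$R_j = T/(h_1 \cdots h_j), \qquad G = R_1 \oplus \cdots \oplus R_N, \qquad \Lambda = \End_T(G).$$
Then $\Lambda$ has global dimension at most $d+2$. For every MCM $R_N$-module $M$, the right $\Lambda$-module $\Hom_T(G,M)$ has projective dimension at most $d$.
\end{lemma}

\begin{proof}
Put $R_0 = 0$, and consider the projective right $\Lambda$-modules $P_j = \Hom_T(G,R_j)$. The component of $P_j$ belonging to the summand $R_i$ of $G$ is
$$\Hom_T(R_i,R_j) = \begin{cases} R_j & \text{if } i \geq j, \\ h_{i+1} \cdots h_j R_j & \text{if } i < j. \end{cases}$$
Multiplication by $h_j$ embeds $R_{j-1}$ in $R_j$, and gives an exact sequence
$$0 \to P_{j-1} \to P_j \to L_j \to 0.$$
The $i$'th component of $L_j$ is $T/(h_j)$ for $i \geq j$, and zero for $i<j$. Thus $L_j$ is free over $T/(h_j)$, which is a regular local ring of dimension $d$. It follows that $\overline{L}_j = L_j / \mathfrak{t}L_j$ is the quotient of $L_j$ by a regular sequence of $d$ central elements. Its projective dimension over $\Lambda$ is therefore at most $d+1$.

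For $j<N$, the surjection $R_{j+1} \to R_j$ induces a map $P_{j+1} \to P_j$. Its composite with the embedding $P_j \to P_{j+1}$ is multiplication by $h_{j+1} \in \mathfrak{t}$, so it induces a map $\overline{L}_{j+1} \to \overline{L}_j$. On the components with $i > j$ this is the identity of $T/\mathfrak{t}$. Setting $\overline{L}_{N+1} = 0$, we get exact sequences
$$0 \to \overline{L}_{j+1} \to \overline{L}_j \to \Sigma_j \to 0 \qquad (1 \leq j \leq N),$$
in which $\Sigma_j$ is one dimensional over $T/\mathfrak{t}$. So $\Sigma_j$ is simple, of projective dimension at most $d+2$.

The endomorphism ring $R_j$ of $P_j$ is local, so $\Sigma_j$ is its only simple quotient. Hence every simple right $\Lambda$-module is one of the $\Sigma_j$. As $\Lambda$ is module-finite over a Noetherian local ring, its global dimension is the largest projective dimension of a simple module. This proves the first claim.

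Since $R_N$ is Gorenstein, an MCM module $M$ is the kernel of a map between finitely generated free $R_N$-modules. Then $\Hom_T(G,M)$ is the kernel of a map between projective $\Lambda$-modules, and the second claim follows.
\end{proof}

Next we make this global. The method is that of truncating a resolution of the diagonal, which gives the bound $2 \dim X$ for a smooth quasi-projective variety $X$ in \cite[Section 7]{Ro2}.

\begin{lemma}\label{global}
Let $Y$ be a smooth projective $k$-variety of dimension $e+1$. Let $D = E_1 + \cdots + E_N$ be a sum of smooth prime divisors on $Y$, with repetitions allowed, viewed as a closed subscheme. Then
$$\dim \Dsg(D) \leq 2e \qquad \text{and} \qquad \dim \Db(D) \leq 2e+2.$$
\end{lemma}

\begin{proof}
Put $G = \bigoplus_{j=1}^N \cO_{E_1 + \cdots + E_j}$ and $\cA = \sHom(G,G)$. This is a coherent sheaf of algebras on $D$. Let $\varepsilon$ be the idempotent belonging to the summand $\cO_D$ of $G$. The functor $F \mapsto F\varepsilon$, from sheaves of right $\cA$-modules to $\cO_D$-modules, is exact. It satisfies $\cA \varepsilon = G$ and $\sHom(G,M) \varepsilon = M$.

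Let $z$ be a point of $D$, not necessarily closed. Apply Lemma \ref{local} to the ring $\cO_{Y,z}$ and the local equations of those $E_j$ which contain $z$. The stalk $G_z$ has the same indecomposable summands as the module in that lemma. Hence $\cA_z$ has global dimension at most $\dim \cO_{D,z} + 2$. Moreover, if $M$ is a coherent sheaf with MCM stalks, then $\sHom(G,M)_z$ has projective dimension at most $\dim \cO_{D,z}$.

Let $p_1, p_2 \colon D \times D \to D$ be the projections. By a bimodule we mean a sheaf of right modules over $\cB = \cA^{\mathrm{op}} \boxtimes \cA$. Let $\Delta$ be the bimodule $\cA$, placed on the diagonal. Fix an ample line bundle $\cO(1)$ on $D$. Then $\cO(1) \boxtimes \cO(1)$ is ample, so there is a resolution
$$\cdots \to P_1 \to P_0 \to \Delta \to 0$$
in which $P_i$ is a finite sum of copies of $\cA(-l_i) \boxtimes \cA(-l_i)$, for some integer $l_i$. For $t \geq 0$, let $P_{\leq t}$ be the complex $P_t \to \cdots \to P_0$, and let $K_t$ be the image of $P_{t+1} \to P_t$. We have an exact triangle
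\begin{equation}\label{diagonal}
P_{\leq t} \to \Delta \xrightarrow{\ \theta_t \ } K_t[t+1] \to.
\end{equation}
The sheaves $\Delta$ and $P_i$ are flat over $p_1^{-1} \cA$, and hence so is $K_t$.

For a bounded complex $F$ of coherent right $\cA$-modules and a bounded complex $K$ of bimodules, put
$$\Phi(F,K) = Rp_{2*} \bigl( p_1^{-1}F \otimes^L_{p_1^{-1}\cA} K \bigr).$$
Then $\Phi(F, \Delta) = F$. The complex $\Phi(F,P_i)$ is a sum of copies of $R\Gamma(D,F(-l_i)) \otimes_k \cA(-l_i)$, and so it is a finite sum of shifts of $\cA(-l_i)$. Consequently $\Phi(F,P_{\leq t}) \varepsilon$ belongs to $\langle G_t \rangle_{t+1}$, where
$$G_t = G(-l_0) \oplus \cdots \oplus G(-l_t).$$
Note that $G_t$ does not depend on $F$. From (\ref{diagonal}) we conclude the following.
\begin{equation*}
\text{If } \Phi(F, \theta_t) = 0, \text{ then } F\varepsilon \text{ belongs to } \langle G_t \rangle_{t+1} \text{ in } \Db(D). \tag{$\dagger$}
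\end{equation*}

Suppose first that $F = \sHom(G,M)$, where $M$ is a coherent sheaf with MCM stalks, and let $F'$ be any coherent right $\cA$-module. The stalk of $\sExt^b_{\cA}(F,F')$ at $z$ vanishes when $b > \dim \cO_{D,z}$. So this coherent sheaf has support of dimension at most $e-b$. The spectral sequence
$$H^a \bigl( D, \sExt^b_{\cA}(F,F') \bigr) \Longrightarrow \Ext^{a+b}_{\cA}(F,F')$$
now shows that $\Ext^m_{\cA}(F,F') = 0$ for $m > e$.

Since $K_{2e}$ is flat over $p_1^{-1}\cA$, the complex $\Phi(F,K_{2e})$ is the derived direct image of a coherent sheaf. Its cohomology sheaves $\mathcal{H}^a$ are therefore coherent, and vanish unless $0 \leq a \leq e$. For these $a$ we have $\Ext_{\cA}^{2e+1-a}(F, \mathcal{H}^a) = 0$. Thus every morphism $F \to \Phi(F,K_{2e})[2e+1]$ is zero, and ($\dagger$) shows that $M$ belongs to $\langle G_{2e} \rangle_{2e+1}$. As $D$ is projective and Gorenstein, every object of $\Dsg(D)$ is isomorphic to a shift of such a sheaf $M$, namely a high syzygy in a locally free resolution. This proves the first inequality.

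For the second, we show that $\theta_{2e+2}$ itself is zero. Let $z \in D$ be a closed point, and put $\Lambda = \cA_z$. The stalk $\cB_{(z,z)}$ is a central localization of $\Lambda^{\mathrm{op}} \otimes_k \Lambda$, and is module-finite over a local ring. Since $k$ is algebraically closed, its simple left modules have the form $\Sigma \otimes_k \Sigma'$, for a simple right $\Lambda$-module $\Sigma$ and a simple left $\Lambda$-module $\Sigma'$. The standard isomorphism
$$\Tor_b^{\cB_{(z,z)}}(\Lambda, \Sigma \otimes_k \Sigma') \simeq \Tor_b^{\Lambda}(\Sigma, \Sigma')$$
shows that the stalk of $\Delta$ at $(z,z)$ has projective dimension at most $e+2$. So the coherent sheaves $\sExt^b_{\cB}(\Delta, K_{2e+2})$ vanish for $b > e+2$. They are supported on the diagonal, which has dimension $e$. Hence $\Ext_{\cB}^{2e+3}(\Delta, K_{2e+2}) = 0$, and $\theta_{2e+2} = 0$.

Given a bounded complex $M$ of coherent sheaves, let $F = \sHom(G,M)$, formed termwise. Then $F \varepsilon = M$, and ($\dagger$) shows that $M$ belongs to $\langle G_{2e+2} \rangle_{2e+3}$.
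\end{proof}

We come to the second main result. In its proof we resolve the pair $(U,Z)$ rather than the scheme $Z$. The total transform of $Z$ has finite Tor-dimension over $Z$, so that bounded complexes can be pulled back to it.

\begin{theorem}\label{upper}
For every complete intersection $A$ as in the introduction,
$$\dim \Dsg(A) \leq 2(n+c-2) \qquad \text{and} \qquad \dim \Db(A) \leq 2(n+c-1).$$
\end{theorem}

\begin{proof}
Put $e = n+c-2$. By (\ref{orlov}) and the sentence following it, it suffices to prove the two bounds for $Z$.

Write $Q = \cO_{X,x}$, where $X$ is a projective variety, and put $V = X \times \mathbb{P}^{c-1}_k$. Then $V$ has dimension $e+1$, and $U = V \times_X \Spec Q$. Let $\overline{Z}$ be the closure of $Z$ in $V$. There exist a smooth projective variety $Y$ and a generically finite surjection $Y \to V$, such that the preimage of $\overline{Z}$ is a divisor with strict normal crossings. In positive characteristic this is \cite[Theorem 4.1]{deJ}. In characteristic zero we take the map to be birational, using \cite{Hir}.

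Let $\pi \colon Y' \to U$ be the base change of this map to $U$. As $Y'$ is integral and $\pi$ is surjective, the scheme $D' = Y' \times_U Z$ is an effective Cartier divisor on $Y'$. Let $D$ be the divisor on $Y$ obtained by taking the closures of its components, with the same multiplicities. Then $D' = D \times_X \Spec Q$, and $D$ is a sum of smooth prime divisors, so Lemma \ref{global} applies to it. A bounded complex of coherent sheaves on $D'$ spreads out to an open subscheme of $D$, and then extends to an object of $\Db(D)$. Restriction from $D$ to $D'$ is therefore dense, and we get
$$\dim \Dsg(D') \leq 2e, \qquad \dim \Db(D') \leq 2e+2.$$

We claim that $\cO_U$ is a direct summand of $R\pi_* \cO_{Y'}$. In characteristic zero the two are isomorphic, since $Y \to V$ is a resolution and $V$ is smooth along $U$. In positive characteristic we use \cite[Theorem 1.4]{Bha}. This says that on a Noetherian $\mathbb{F}_p$-scheme, the map from the structure sheaf to its derived direct image splits for every proper surjection, provided it splits for every finite surjection. So let $\rho \colon U' \to U$ be finite and surjective. Then
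$$Q[\chi_1, \dots, \chi_c] \subseteq \bigoplus_{l \geq 0} H^0 \bigl( U', \rho^* \cO(l) \bigr)$$
is a finite extension of graded rings. The smaller ring is regular of positive characteristic, so the extension has a linear retraction by \cite{Hoc}. The degree zero component of this map is still a retraction, and it induces a splitting of $\cO_U \to \rho_* \cO_{U'}$. This proves the claim.

Now let $g \colon D' \to Z$ be the projection. Since $U$ is regular, the map $\pi$ has finite Tor-dimension. A local equation of $Z$ remains a nonzerodivisor on $Y'$, so $Y'$ and $Z$ are Tor-independent over $U$. It follows that $g$ has finite Tor-dimension, and that $Rg_* \cO_{D'}$ is the derived restriction of $R\pi_* \cO_{Y'}$ to $Z$. By the claim, it has $\cO_Z$ as a direct summand.

Thus, for $M \in \Db(Z)$, the complex $Lg^*M$ lies in $\Db(D')$, and $M$ is a direct summand of
$$Rg_* Lg^* M \simeq M \otimes^L Rg_* \cO_{D'}.$$
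So $Rg_* \colon \Db(D') \to \Db(Z)$ is dense. As $g$ is proper and of finite Tor-dimension, this functor preserves perfect complexes. It therefore induces a dense functor $\Dsg(D') \to \Dsg(Z)$, and both bounds follow.
\end{proof}

\begin{corollary}\label{twosided}
If $f_1, \dots, f_c$ belong to $\n^{2n}$, then
$$n+c-2 \leq \dim \Dsg(A) \leq 2(n+c-2).$$
If in addition $A$ is Artinian, then $2c-2 \leq \dim \stmod A \leq 4c-4$.
\end{corollary}

\begin{remarks}
(i) For a hypersurface in $n$ variables, Theorem \ref{upper} bounds the dimension of the category of matrix factorizations by $2n-2$. The singularity need not be isolated or reduced. When it is isolated, the bound does not involve the Tjurina algebra, in contrast to those in \cite{BFK, DaT}.

(ii) We do not close the gap in Corollary \ref{twosided} in general. It is the same factor of two that separates the bounds $\dim X$ and $2 \dim X$ for a smooth variety $X$ in \cite{Ro2}, where D.\ Orlov conjectured in \cite{Or3} that the lower one is correct. Corollary \ref{truncated} shows that our lower bound cannot be raised for Artinian rings. Nor do we determine whether Theorem \ref{groups} is sharp for elementary abelian groups when $2 < p < 2r$.
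\end{remarks}

\end{document}
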